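# On Distributed Colouring of High-Degree Graphs: A Tight $\log^* n$ Lower Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many rounds a randomised LOCAL algorithm needs to colour an $n$-vertex graph of large maximum degree $\Delta$. For $\Delta\ge\operatorname{polylog}n$, it is known that $O(\log^*n)$ rounds suffice for $\Delta+1$ colours. The $\Omega(\log^*n)$ lower bound of Linial and Naor concerns rings and gives nothing in this regime. It has been open whether constant time is possible, even with $O(\Delta)$ colours. We show that it is not.

- Every randomised $O(\Delta)$-colouring algorithm needs $\min\{(1-o(1))\log^*\Delta,\ \Omega(\log_\Delta n)\}$ rounds. This holds on trees, with shared randomness, and for success probability as small as $e^{-\Omega(\sqrt n)}$.
- For $\ln^3n\le\Delta\le n^{1/(48\log^*n)}$, the randomised complexity of $(\Delta+1)$-colouring is therefore $\Theta(\log^*n)$. With $C\Delta$ colours, for a large constant $C$, it is $(1-o(1))\log^*n$, with leading constant exactly one.
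- An algorithm with a constant number $T$ of rounds needs $\Delta\cdot(\ln^{(T)}\Delta)^{\Omega(1)}$ colours.

The proof combines round elimination with a sequence of changes of measure. These produce a rare neighbourhood in which every colour is blocked.

## 1 Introduction

In the LOCAL model [Lin92], the vertices of a graph exchange messages of arbitrary size with their neighbours in synchronous rounds. In the *$q$-colouring problem*, each vertex must output a colour from $[q]=\{1,\dots,q\}$ that differs from the colours of its neighbours. The central case is $q=\Delta+1$.

Large degrees make randomised colouring easier, because the relevant random variables are concentrated. For $\Delta\ge\log^{2+\Omega(1)}n$, a $(\Delta+1)$-colouring can be computed in $O(\log^*n)$ rounds [HNT21]. The fast algorithms for this regime build on the following procedure of Schneider and Wattenhofer [SW10], shown here in the form we use later.

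> **Multi-Colour Trial (MCT).** In each round, every uncoloured vertex draws several random colours from a fresh palette and sends them to its neighbours. If one of these colours was not drawn by any neighbour of smaller identifier, the vertex adopts it.

When a $1/k$ fraction of the vertices is uncoloured, each of them can afford about $k$ draws, and the fraction drops to $e^{-\Omega(k)}$. This is the source of the $\log^*n$ in the running time.

**Why does the ring lower bound not apply?** Linial [Lin92] and Naor [Nao91] showed that colouring a ring with three colours takes $\Omega(\log^*n)$ rounds. This bound disappears when the palette is large: with $O(\log n)$ colours, a ring can be coloured in one round.

Maus and Ruff [MR25] recently showed that two rounds of random colour trials suffice on hyperbolic random graphs, and they asked about general graphs. Is there a constant-round $(\Delta+1)$-colouring algorithm, or at least an $O(\Delta)$-colouring algorithm, for all graphs whose maximum degree is at least polylogarithmic? They rank this among the most fundamental open problems in distributed computing. They also note that the published lower bounds for large $\Delta$ exclude only deterministic one-round algorithms.

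### 1.1 Our Contribution

We answer this question in the negative. We write $\exp^{(j)}$ and $\ln^{(j)}$ for $j$-fold iterates, and $\log^*x=\min\{j:\ln^{(j)}x\le1\}$. For integers $T\ge1$ and $q\ge\Delta\ge3$, let
$$C=\frac q\Delta,\qquad \tau=\exp^{(T)}\Big((C\log^*\Delta)^{10^{4T}}\Big).$$

**Theorem 1 (Lower bound).** *Suppose that $\tau\le\Delta$ and $n\ge\Delta^{48T}$. For every $T$-round randomised LOCAL algorithm there is an $n$-vertex tree of maximum degree $\Delta$ on which it computes a proper $q$-colouring with probability at most $e^{-\sqrt n/4}$. This holds even if the identifiers are $1,\dots,n$ and the vertices have shared randomness.*

Solving $\tau\le\Delta$ for $T$ gives the following.

**Corollary 2 (Number of rounds).** *A randomised algorithm that $C\Delta$-colours all $n$-vertex trees of maximum degree $\Delta$ with probability more than $e^{-\sqrt n/4}$ needs at least*
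$$\min\Big\{\log^*\Delta-\log^*(C\log^*\Delta)-5,\ \Big\lfloor\frac{\log_\Delta n}{48}\Big\rfloor\Big\}$$
*rounds.*

In particular, constant time is impossible for every unbounded $\Delta\le n^{o(1)}$.

**How many vertices can be coloured in $T$ rounds?** Theorem 1 follows from a statement about a single vertex. It says that no algorithm reduces the uncoloured fraction much faster than MCT, which gains one exponential per round.

**Theorem 3 (Uncoloured vertices).** *Suppose that $\tau\le\Delta$. Give the vertices of the infinite $\Delta$-regular tree independent, identically distributed labels. Let $A$ be any rule that maps the radius-$T$ view of a vertex to a colour in $[q]$ or to the symbol $\bot$. Let $p_\bot$ be the probability that a given vertex outputs $\bot$, and let $p$ be the probability that it outputs the same colour as one of its neighbours. Then*
$$p_\bot+q\Delta\sqrt p\ \ge\ 1/\tau .$$

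**Matching algorithms.** The next theorem uses only known ideas [SW10, BE10, KP11, BEPS16]. We prove it because we need the exact number of rounds.

**Theorem 4 (Upper bounds).**

1. *For $1\le T<\log^*n$, MCT colours every graph with $O(\Delta\ln^{(T)}n+\ln^2n)$ colours in $T$ rounds w.h.p.*
2. *Trees with $\Delta\ge64\ln^2n$ can be $(\Delta+1)$-coloured in $O(\log_\Delta n)$ rounds w.h.p.*

Here w.h.p. means with probability $1-O(1/n)$.

**Corollary 5 (Tight bounds).** *The following hold for randomised algorithms that succeed w.h.p.*

1. *Let $\ln^3n\le\Delta\le n^{1/(48\log^*n)}$. The complexity of $(\Delta+1)$-colouring is $\Theta(\log^*n)$. For every sufficiently large constant $C$, the complexity of $C\Delta$-colouring lies between $\log^*n-O(\log^*\log^*n)$ and $\log^*n$.*
2. *On trees with $\ln^3n\le\Delta\le n^{1/48}$, the complexity of $(\Delta+1)$-colouring is $\Theta(\min\{\log^*n,\log_\Delta n\})$.*
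3. *Let $T$ be constant and $\Delta=\lfloor n^{1/(48T)}\rfloor$. The least number of colours achievable in $T$ rounds is $\Delta\cdot(\ln^{(T)}n)^{\Theta(1)}$, where the constants depend on $T$.*

### 1.2 Background on Distributed Graph Colouring

Without assumptions on $\Delta$, randomised $(\Delta+1)$-colouring can be done in $\tilde O(\log^{5/3}\log n)$ rounds [CLP18, GG24]. Deterministically, $O(\sqrt\Delta+\log^*n)$ rounds suffice [FK26]. For hyperbolic random graphs, the work of Maus and Ruff has been continued in [LLP26, MRSS26].

For palettes larger than $\Delta$, lower bounds in terms of $\Delta$ are known for one-round algorithms [SV93, KW06, Mau21] and for a weakened LOCAL model [HKMS16]. The bounds for $\Delta$-colouring [BFH+16, BBKO22] rely on the palette being too small for the greedy algorithm. We know of no earlier super-constant lower bound for randomised $(\Delta+1)$-colouring with $\Delta\ge\log n$.

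### 1.3 Background on Lower Bound Techniques

Round elimination goes back to [Lin92, Nao91] and was made into a general method in [BFH+16, Bra19]. We use three further ideas from earlier work.

- Orienting each edge separately for each colour, and counting the vertices that win a colour against almost all neighbours, is the method of [KW06, HKMS16].
- Matching colours to neighbours that can block them appears in [BBKO22].
- Averaging out the outermost layer of a view, and bounding the influence of a single branch, is central to the self-reduction technique [KS25, BCDO26, BDO26] and to the recent lower bound for maximal independent set [KS26].

To our knowledge, the density lemma of Section 5 and the change of measure of Section 6 are new.

## 2 A Bird's Eye View of the Proof

This section is informal, and nothing later depends on it.

### 2.1 Blocking and Supply

Two neighbours cannot both take colour $c$. So, once we know everything that both of them see, one of them has essentially no chance of taking $c$. We say that its neighbour *blocks* $c$. Our goal is to show that with probability $1/\tau$ all $q$ colours are blocked at a vertex.

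We first work backwards and define blocking for views of radius $T-1,T-2,\dots,0$. The definition ensures that a neighbour which blocks $c$ at radius $t$ can, with non-negligible probability, be extended to one that blocks $c$ at radius $t+1$. Such neighbours form the *supply* for $c$.

We then work forwards and grow a view layer by layer, keeping many blockers for every colour. There are more colours than neighbours, so most colours must be blocked by chance. A few *exceptional* colours are not. For these we *plant* blockers from the supply, by changing the distribution of the next layer.

### 2.2 Counting Exceptional Colours

The views at which colour $c$ is exceptional span few edges, since every such edge blocks $c$ at one of its ends. We show that a locally defined set spanning few edges has measure about $1/\Delta$. A typical vertex therefore has about $C$ exceptional colours.

The general bound for independent sets defined by local rules is $\Theta(\ln\Delta/\Delta)$ [RV17], and a loss of $\ln\Delta$ would be fatal here. We lose only a factor $O((\log^*\Delta)^2)$ per round.

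Some dependence on $\log^*\Delta$ is natural. Take random vertex classes of densities $w_j/\Delta$, where $w_{j+1}=\exp(w_1+\dots+w_j)$, and select each vertex that has no neighbour in an earlier class. Every class contributes measure about $1/\Delta$, and no edge joins selected vertices of different classes.

### 2.3 Rare Vertices Have More Room

The main difficulty is that planting is visible to the algorithm. A vertex with $k$ planted blockers occurs with probability about $e^{-k}$. Such vertices are so rare that each can be given $e^k$ exceptional colours in the next round, far more than its supply can handle.

We overcome this by giving each colour a *rank* $w$ at each view and maintaining two properties.

1. A colour of rank $w$ has supply at least $w^\gamma$.
2. Among the colours of rank at most $w$, only about $w^\delta$ can be nearly unblocked, where $\delta\le\gamma/4$.

For large ranks, the loss caused by rarity is absorbed by $w^\delta$. Colours of small rank involve few neighbours, so we can afford to *force* these neighbours to be rare in the same way as the vertex itself. Among equally rare vertices, rarity gives no advantage. Forcing and planting together cost one exponential per round.

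## 3 Conclusion

Constant-time $O(\Delta)$-colouring is impossible on worst-case graphs of polylogarithmic degree, and MCT is optimal there up to a factor $1+o(1)$ in the number of rounds.

**Future directions.**

- First, our bound is only a constant for $\Delta=n^{\Omega(1)}$, and we do not settle general graphs in this range. By Theorem 4, hard instances cannot be trees. Cliques joined by random bipartite graphs, as in [KS26], are natural candidates.
- Second, the exponent in Corollary 5(3) is not determined.
- Third, our proof uses the independence of the branches of a tree, so it does not apply to edge colouring.

## Outline of the rest of the paper

Section 4 introduces views, weightings and blocking rules. Section 5 proves the structural lemmas. Section 6 proves Theorem 3, and Section 7 derives Theorem 1 and Corollary 2. Section 8 contains the upper bounds.

## 4 Views, Weightings and Blocking Rules

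In the LOCAL model, a vertex initially knows $n$, $\Delta$, its identifier, its numbered ports and its random bits. In Sections 4–6 we fix $T,\Delta,q$ with $\tau\le\Delta$ and put
$$J=\log^*\Delta\ge2,\qquad \kappa_t=\frac{(600J^2)^t}{\Delta},\qquad \kappa=\kappa_T,\qquad K=q\kappa=C(600J^2)^T .$$

**Views.** Number the edges of the infinite $\Delta$-regular tree by $[\Delta]$, so that every vertex has one edge of each number. These numbers serve as ports. The *$t$-view* of a vertex consists of the labels within distance $t$, indexed by the port sequences that lead to them. All functions are assumed measurable. Conditioning on a view means integrating over the remaining labels.

Fix a root and a radius $t$. Let $X$ and $Y_i$ be the $t$-views of the root and of its $i$-th neighbour. Let $Z$ and $Z_i$ be their $(t+1)$-views. We write $\mathbb E_x$ for expectation given $X=x$. Since different branches of the tree are disjoint, the following facts hold.

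- **(V1)** $Z$ carries the same information as $(X;Y_1,\dots,Y_\Delta)$. Given $X$, the views $Y_1,\dots,Y_\Delta$ are independent.
- **(V2)** The pairs $(X,Y_i)$ and $(Y_i,X)$ have the same distribution.
- **(V3)** Given $(X,Y_i)$, the views $Z$ and $Z_i$ are independent. The law of $Z_i$ given $(X,Y_i)=(x,y)$ equals the law of $Z$ given $(X,Y_i)=(y,x)$.

Accordingly, we write $(t+1)$-views as $z=(x;y_1,\dots,y_\Delta)$. An *$i$-pair* is a pair $(x,y)$ of views that can occur at the two ends of an edge numbered $i$.

**Weightings.** A *$t$-weighting* $(\varphi,\psi)$ consists of a function $\varphi\ge0$ on $t$-views and, for each $i$, a function $\psi_i\ge0$ on $i$-pairs, such that
$$\mathbb E\,\varphi(X)\le1,\qquad \psi_i(x,y)=\psi_i(y,x),\qquad \mathbb E_x\,\psi_i(x,Y_i)\le\varphi(x).$$
For a function $f$ on $t$-views, define
$$\mu(f)=\mathbb E[\varphi(X)f(X)],\qquad Q(f)=\sum_i\mathbb E[\psi_i(X,Y_i)f(X)f(Y_i)] .$$
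We identify sets with their indicator functions, and we call $\mu(1)$ the *mass*. The *uniform* weighting has $\varphi=\psi_i=1$.

A weighting is *$\rho$-dense on a set $S$* if
$$\mu(f)^2\le\rho\,\big(Q(f)+\mu(f)\big)\qquad\text{for all $f$ with values in $[0,1]$ that vanish outside $S$.}$$
This is an analogue of the Motzkin–Straus form of Turán's theorem [MS65].

The *restriction* of a weighting to a set $G$ multiplies $\varphi(x)$ by $\mathbf 1_G(x)$ and $\psi_i(x,y)$ by $\mathbf 1_G(x)\mathbf 1_G(y)$. Restriction preserves density, because it amounts to replacing $f$ by $f\mathbf 1_G$.

**Blocking rules.** A *blocking rule* on $t$-views is a family of $\{0,1\}$-valued functions $B_i^c$ on $i$-pairs, for $i\in[\Delta]$ and $c\in[q]$, such that
$$B_i^c(x,y)+B_i^c(y,x)\ge1 .$$
We read $B_i^c(x,y)=1$ as "$y$ blocks $c$ at $x$". Given a blocking rule, let
$$b(z,c)=\sum_iB_i^c(x,y_i),\qquad p_i^c(x)=\mathbb E_xB_i^c(x,Y_i).$$
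Thus $b(z,c)$ is the number of blockers of $c$. Given also a weighting, let
$$\lambda(x,c)=\frac1{\varphi(x)}\sum_i\mathbb E_x\big[\psi_i(x,Y_i)B_i^c(x,Y_i)\big],$$
with $\lambda(x,c)=0$ if $\varphi(x)=0$.

**Lemma 6 (Counting lemma).** *Let the weighting be $\rho$-dense on $S$, and let $k\ge1$. Then $U=\{x\in S:\lambda(x,c)\le k\}$ satisfies $\mu(U)\le3\rho k$.*

*Proof.* On every pair, one end blocks $c$ at the other. By (V2),
$$Q(U)\le2\mu(\lambda(\cdot,c)\mathbf 1_U)\le2k\mu(U).$$
Hence $\mu(U)^2\le\rho(2k+1)\mu(U)$. ∎

## 5 Structure of Views: Influence, Density & Supply

### 5.1 Lifting a Weighting

A *tilt* for a $t$-weighting is a family of functions $h_i>0$ on $i$-pairs with
$$\mathbb E_xh_i(x,Y_i)=1\qquad\text{and}\qquad\psi_i(x,y)\le\varphi(x)h_i(x,y).$$
Let $H(z)=\prod_ih_i(x,y_i)$. We write $\tilde{\mathbb P}_x$ and $\tilde{\mathbb E}_x$ for the law of $Z$ given $X=x$, reweighted by $H$. Under this law the $Y_i$ are still independent.

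For an $i$-pair $(z,z')$ of $(t+1)$-views with underlying $t$-views $(x,y)$, define the *lift* by
$$\varphi^+(z)=\varphi(x)H(z),\qquad \psi_i^+(z,z')=\psi_i(x,y)\,\frac{H(z)}{h_i(x,y)}\,\frac{H(z')}{h_i(y,x)} .$$
By (V1) and (V3), the last factor has conditional mean one given $z$. So the lift is a $(t+1)$-weighting with the same mass. We denote its forms by $\mu^+$ and $Q^+$. With $h_i=1$, the uniform weighting lifts to the uniform weighting.

Now let $f,f_1,\dots,f_\Delta$ be functions on $(t+1)$-views such that, for some $N\ge0$,
$$0\le f_i\le f\le1,\qquad \sum_i(f-f_i)\le Nf. \tag{1}$$
Put
$$\alpha(x)=\tilde{\mathbb E}_xf(Z),\qquad\alpha_i(x,y)=\tilde{\mathbb E}_x[f_i(Z)\mid Y_i=y].$$
Then $\mu^+(f)=\mu(\alpha)$, and (V3) gives
$$R:=\sum_i\mathbb E[\psi_i^+(Z,Z_i)f_i(Z)f_i(Z_i)]=\sum_i\mathbb E[\psi_i(X,Y_i)\,\alpha_i(X,Y_i)\,\alpha_i(Y_i,X)]. \tag{2}$$

**Lemma 7 (Influence lemma).**

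1. *If $\alpha(x)>0$, then*
$$\sum_i\tilde{\mathbb P}_x\big(\alpha_i(x,Y_i)\le\alpha(x)/2\big)\le8\big(N+\ln(1/\alpha(x))\big).$$
2. *Let $0<a_-<a_+\le1$ and $g=\alpha\cdot\mathbf 1\{a_-<\alpha\le a_+\}$. Then*
$$Q(g)\le4R+16a_+\big(N+\ln(1/a_-)\big)\mu(g).$$

*Proof.* For part 1, let $I_i$ be the indicator of $\alpha_i(x,Y_i)\le\alpha(x)/2$. Let $L=\sum_iI_i$ and $\ell=\tilde{\mathbb E}_xL$. By (1),
$$\tilde{\mathbb E}_x[fL]\le\sum_i\tilde{\mathbb E}_x[f_iI_i]+N\alpha(x)\le\alpha(x)(\ell/2+N).$$
Apply Jensen's inequality under the law reweighted by $f/\alpha(x)$, and then use the independence of the $I_i$:
$$\alpha(x)\,e^{-\ell/2-N}\le\tilde{\mathbb E}_x[fe^{-L}]\le\tilde{\mathbb E}_xe^{-L}\le e^{-(1-1/e)\ell}.$$
Since $1/2-1/e>1/8$, part 1 follows.

For part 2, first consider the pairs with $\alpha_i(x,y)>\alpha(x)/2$ and $\alpha_i(y,x)>\alpha(y)/2$. By (2), they contribute at most $4R$ to $Q(g)$.

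Next consider the pairs with $\alpha_i(x,y)\le\alpha(x)/2$. Using $g(y)\le a_+$, the bound $\psi_i\le\varphi h_i$ and part 1, they contribute at most $8a_+(N+\ln(1/a_-))\mu(g)$. By (V2), the same bound holds for the pairs with $\alpha_i(y,x)\le\alpha(y)/2$. ∎

### 5.2 Density Lemma

The error term in Lemma 7 is small on intervals whose endpoints differ by an exponential. Few such intervals are needed.

**Lemma 8 (Intervals).** *For $N\ge8$, there are $J$ disjoint intervals $(a_-,a_+]\subseteq(0,N^{-2}]$ that cover $(\Delta^{-2},N^{-2}]$ and satisfy $a_+\ln(1/a_-)\le1/N$.*

*Proof.* Let $v_0=N$ and $v_{j+1}=e^{v_j/2}$. Take the intervals $(v_{j+1}^{-2},v_j^{-2}]$ for $0\le j<J$. The sequence $v_j$ is increasing, and on the $j$-th interval $a_+\ln(1/a_-)=1/v_j\le1/N$. Since $v_j\ge8$, we have $v_{j+1}/4\ge e^{v_j/4}$. Hence $v_J\ge\exp^{(J)}(2)\ge\Delta$. ∎

**Lemma 9 (Density lemma).** *Let a $t$-weighting be $\rho$-dense on $S$, with $\rho\ge1/\Delta$. Then its lift by any tilt is $200J^2\rho$-dense on $\{z:x\in S\}$. In particular, the uniform $t$-weighting is $\kappa_t$-dense on the set of all $t$-views.*

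*Proof.* Let $f$ take values in $[0,1]$ and vanish outside $\{z:x\in S\}$. Choose $f_i=f$, so that (1) holds with $N=0$ and $R=Q^+(f)$. The function $\alpha$ vanishes outside $S$. Write $E=Q^+(f)+\mu^+(f)$.

Split $\alpha$ according to its value. Use the interval $(1/64,1]$, the $J$ intervals of Lemma 8 for the parameter $8$, and a remainder $g_0\le\Delta^{-2}$. Each of the $J+1$ intervals satisfies $a_+\ln(1/a_-)\le5$. For the corresponding piece $g$, Lemma 7 gives
$$Q(g)+\mu(g)\le4Q^+(f)+81\mu(g)\le81E .$$
By density, $\mu(g)\le9\sqrt{\rho E}$. The remainder satisfies $\mu(g_0)\le\min\{\rho,\mu^+(f)\}\le\sqrt{\rho E}$. Summing,
$$\mu^+(f)\le(9J+10)\sqrt{\rho E}\le14J\sqrt{\rho E},$$
which proves the first claim.

For the uniform $0$-weighting, $X$ and $Y_i$ are independent, so $Q(f)=\Delta\mu(f)^2$. This weighting is therefore $1/\Delta$-dense, and the second claim follows by induction. ∎

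### 5.3 Supply Lemma

Fix a blocking rule on views of some radius and a parameter $N\ge8$. Let $\theta=N^{-10}$. The *supply* of colour $c$ at a view $x$ is
$$\sigma(x,c)=\sum_i\min\{1,\ p_i^c(x)/\theta\}.$$
For a fixed colour $c$, we use the functions
$$f=\mathbf 1\{\sigma(\cdot,c)\le N\},\qquad f_i=f\cdot\mathbf 1\{p_i^c<\theta\}. \tag{3}$$
They satisfy (1), because at most $\sigma(x,c)$ indices have $p_i^c(x)\ge\theta$. Since one end of every pair blocks the other, they also satisfy
$$\sum_i\mathbb E[f_i(X)f_i(Y_i)]\le2\sum_i\mathbb E[f_i(X)p_i^c(X)]\le2\theta N\,\mathbb Ef. \tag{4}$$

**Lemma 10 (Initial supply).** *For every blocking rule on $0$-views and $8\le N\le\Delta/2$,*
$$\mathbb P\big(\exists c:\sigma(X,c)\le N\big)\le8CN^{-9}.$$

*Proof.* Fix $c$. For $0$-views, the left side of (4) equals $\sum_i(\mathbb Ef_i)^2$. By (1),
$$\sum_i\mathbb Ef_i\ge(\Delta-N)\,\mathbb Ef\ge\Delta\,\mathbb Ef/2.$$
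By Cauchy–Schwarz, $\Delta(\mathbb Ef)^2/4\le2\theta N\,\mathbb Ef$, and so $\mathbb Ef\le8\theta N/\Delta$. Now sum over the $q$ colours. ∎

The next lemma is our round elimination step.

**Lemma 11 (Supply lemma).** *Let $t+1\le T$ and $8\le N\le\Delta$. Take any blocking rule on $(t+1)$-views, and let $\sigma$ be its supply with parameter $N$. Then there is a blocking rule on $t$-views whose blocker count $b$ satisfies*
$$\mathbb P\big(\exists c:\ \sigma(Z,c)<\min\{N,b(Z,c)\}\big)\le\frac{40JK}N .$$

*Proof.* Fix $c$, and define $f,f_i$ on $(t+1)$-views by (3). We use the uniform weightings and the tilt $h_i=1$. By Lemma 9, these weightings are $\kappa$-dense. Where $f=1$, we have $\sum_ip_i^c\le\sigma\le N$. Lemma 6 and (4), both applied at radius $t+1$, give
$$\mathbb Ef\le3\kappa N,\qquad R\le6\kappa N^{-8}. \tag{5}$$

Define the new rule by
$$B_i^c(x,y)=\mathbf 1\{\alpha_i(x,y)\le\alpha_i(y,x)\}.$$
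Suppose that $\sigma(Z,c)<\min\{N,b(Z,c)\}$. Then $f(Z)=1$, and fewer than $b(Z,c)$ indices have $p_i^c(Z)\ge\theta$. So some $i$ has $f_i(Z)=B_i^c(X,Y_i)=1$. The probability of this event is therefore at most
$$\mathbb E\big[\alpha(X)\mathbf 1\{\alpha(X)\le N^{-2}\}\big]+\sum_i\mathbb E\big[\alpha_i(X,Y_i)\,B_i^c(X,Y_i)\,\mathbf 1\{\alpha(X)>N^{-2}\}\big]. \tag{6}$$

*First term.* Let $g$ be the piece of $\alpha$ on one of the intervals of Lemma 8. By Lemma 7 and (5),
$$Q(g)\le24\kappa N^{-8}+32\mu(g)/N.$$
We have $Ng\le1$, so we may apply density to $Ng$. This gives
$$\mu(g)^2\le\kappa\big(Q(g)+\mu(g)/N\big)\le24\kappa^2N^{-8}+33\kappa\mu(g)/N .$$
Hence $\mu(g)\le33\kappa/N+5\kappa N^{-4}\le34\kappa/N$. Values of $\alpha$ at most $\Delta^{-2}$ contribute at most $\Delta^{-2}\le\kappa/N$. So the first term is at most $(34J+1)\kappa/N$.

*Second term.* Where $\alpha_i(X,Y_i)>N^{-6}$ and $B_i^c(X,Y_i)=1$, we also have $\alpha_i(Y_i,X)>N^{-6}$. By (2) and (5), this case contributes at most $N^6R\le\kappa/N$.

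In the remaining case, $\alpha_i(X,Y_i)\le N^{-6}\le\alpha(X)/2$. Markov's inequality gives $\mathbb P(\alpha(X)>N^{-2})\le3\kappa N^3$. By part 1 of Lemma 7, this case contributes at most
$$N^{-6}\cdot8(N+2\ln N)\cdot3\kappa N^3\le48\kappa N^{-2}\le6\kappa/N.$$

Altogether, (6) is at most $(34J+8)\kappa/N\le40J\kappa/N$. Summing over the colours finishes the proof. ∎

## 6 Analysis of Rare Views (Proof of Theorem 3)

### 6.1 Parameters and Blocking Rules

Let
$$\gamma_t=4^{-t},\qquad\delta=4^{-T},\qquad\varepsilon=\frac1{12T},\qquad\Gamma=\frac{10^4KT}{\delta^2},\qquad s=\Gamma^{1/\delta},$$
$$M_0=s,\qquad M_{t+1}=\exp\big(M_t^{16/\delta}\big),\qquad N_t=M_t^2 .$$
We claim that
$$2M_T\le\tau. \tag{7}$$
Put $d=16/\delta$ and $m_t=2dM_t^{d}$. Then $m_{t+1}=2d\,e^{m_t/2}\le e^{m_t}$, so $2M_T\le m_T\le\exp^{(T)}(m_0)$. Since $CJ\ge2$, we have $\Gamma\le(CJ)^{31T}$. Thus $m_0\le\Gamma^{17\cdot16^T}\le(CJ)^{10^{4T}}$, which proves (7). In particular, $8\le N_t\le M_T\le\Delta/2$ for all $t<T$.

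Let $A$ be the rule of Theorem 3. On $i$-pairs of $(T-1)$-views, define
$$a_i^c(x,y)=\mathbb P\big(A(Z)=c\mid X=x,\ Y_i=y\big),\qquad B_i^c(x,y)=\mathbf 1\{a_i^c(x,y)\le a_i^c(y,x)\}. \tag{8}$$
This is a blocking rule. For $t=T-2,\dots,0$, obtain the rule on $t$-views from the rule on $(t+1)$-views by Lemma 11 with $N=N_{t+1}$.

All these rules are now fixed. The supply of the rule on $t$-views is always taken with parameter $N_t$, so its threshold is $\theta=M_t^{-20}$.

### 6.2 Extending a Robust Weighting

A $t$-weighting, together with a *rank* function $w(x,c)$, is *robust* if the following hold.

- **(R1)** $\varphi\le M_t$, and $\psi_i(x,y)\le M_t\,\varphi(x)$ for all $i$-pairs.
- **(R2)** $s\le w\le M_t$. For every colour $c$ and every $r\ge s$, the weighting is $\kappa_tr^\delta$-dense on $\{x:w(x,c)\le r\}$.
- **(R3)** $\sigma(x,c)\ge w(x,c)^{\gamma_t}$ for every colour $c$ and every $x$ with $\varphi(x)>0$.

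The bound $M_t$ measures how rare the views may be. It is essential that the density in (R2) does not involve $M_t$.

**Proposition 12 (Extension).** *Let $t<T$, and let $(\varphi,\psi)$ with ranks $w$ be a robust $t$-weighting. Then there is a $(t+1)$-weighting $(\varphi',\psi')$ with ranks $w'$ that satisfies (R1) and (R2), has mass at least $\mu(1)-4\varepsilon$, and satisfies*
$$b(z,c)\ge w'(z,c)^{\gamma_{t+1}}\qquad\text{for every $c$ and every $z$ with }\varphi'(z)>0 .$$

*Proof.* Write $M=M_t$, $\theta=M^{-20}$ and $\gamma=\gamma_{t+1}$. Then $\gamma_t=4\gamma$ and $\delta\le\gamma\le1/4$. Let $W=M^{2/\delta}$, so that $W\ge M^8$ and $M_{t+1}=\exp(W^8)$. Define
$$u(x,c)=\max\{w(x,c),\lambda(x,c)\},\qquad w'(z,c)=\min\{W,u(x,c)\}.$$
By Lemma 6 and (R2), for all $k\ge1$ and $r\ge s$,
$$\sum_c\mu\big(\{x:\lambda(x,c)\le k,\ w(x,c)\le r\}\big)\le3Kk\,r^\delta. \tag{9}$$
Below, $\sum_r$ denotes a sum over $r=s,2s,4s,\dots$.

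**Step 1: Exceptional colours.** Call $c$ *exceptional* at $x$ if $\lambda(x,c)<6w(x,c)^\gamma$. Let
$$\Lambda(x)=\sum_{c\text{ exceptional at }x}6\,w(x,c)^{-3\gamma}.$$
By (9), the number of exceptional colours with rank in $[r,2r)$ has $\mu$-integral at most $18K(2r)^{\gamma+\delta}\le36Kr^{\gamma+\delta}$. Using $\delta\le\gamma$ and $1-2^{-\delta}\ge\delta/2$, we get
$$\mu(\Lambda)\le\sum_r216K\,r^{\delta-2\gamma}\le\sum_r216K\,r^{-\delta}\le\frac{432K}{\delta\Gamma}\le\varepsilon .$$
Hence $\mu(\{\Lambda>1\})\le\varepsilon$.

**Step 2: Forced pairs.** Call an $i$-pair $(x,y)$ *forced* if, for some colour $c$,
$$\big[B_i^c(x,y)=1\text{ and }\lambda(x,c)\le W\big]\quad\text{or}\quad\big[B_i^c(y,x)=1\text{ and }\lambda(y,c)\le W\big].$$
This condition is symmetric in $x$ and $y$. For $\varphi(x)>0$, let
$$F_i(x,y)=\frac{\psi_i(x,y)}{\varphi(x)}\,\mathbf 1\{(x,y)\text{ is forced}\},\qquad\Phi(x)=\sum_i\mathbb E_xF_i(x,Y_i).$$
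Then $F_i\le M$ and $\mathbb E_xF_i\le1$. By (V2), and by (9) with $k=W$ and $r=M$,
$$\mu(\Phi)\le2\sum_c\mu\big(\lambda(\cdot,c)\,\mathbf 1\{\lambda(\cdot,c)\le W\}\big)\le6KW^2M^\delta\le6KW^3 .$$
Hence $\mu(\{\Phi>W^4\})\le6K/W\le\varepsilon$. Let
$$G=\{x:\varphi(x)>0,\ \Lambda(x)\le1,\ \Phi(x)\le W^4\}.$$
We have shown that $\mu(G)\ge\mu(1)-2\varepsilon$.

**Step 3: The tilt.** For $x\in G$, we plant blockers for the exceptional colours by means of
$$\Pi_i(x,y)=\sum_{c\text{ exceptional at }x}\frac{6w(x,c)^\gamma}{\sigma(x,c)}\cdot\frac{B_i^c(x,y)}{\max\{p_i^c(x),\theta\}} .$$
By (R3), the first factors sum to at most $\Lambda(x)\le1$. The second factor is at most $1/\theta$ and has mean $\min\{1,p_i^c(x)/\theta\}$. Therefore:

- $\Pi_i\le M^{20}$ and $\mathbb E_x\Pi_i\le1$.
- For each exceptional $c$, the means of its terms sum over $i$ to exactly $6w(x,c)^\gamma$.
- $\sum_i\mathbb E_x\Pi_i\le M^{4\gamma}\Lambda(x)\le M$.

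For $x\in G$, set
$$h_i=\frac{1+F_i+\Pi_i}{1+\mathbb E_xF_i+\mathbb E_x\Pi_i}\ \ge\ \frac{1+F_i+\Pi_i}3. \tag{10}$$
For $x\notin G$, set $h_i=1$.

Let $(\bar\varphi,\bar\psi)$ be obtained by restricting $(\varphi,\psi)$ to $G$ and then dividing $\psi_i$ by $3$ on forced pairs and by $3M$ on all other pairs. This is a weighting. By (R1) and (10), for $x\in G$,
$$\bar\psi_i\le\bar\varphi\,(1+F_i)/3\le\bar\varphi\,h_i.$$
For $x\notin G$, both $\bar\psi_i$ and $\bar\varphi$ vanish. So $h$ is a tilt for $(\bar\varphi,\bar\psi)$. Let $(\varphi^+,\psi^+)$ be the lift.

**Step 4: The tilt is usually bounded.** Let $x\in G$. The variance of $h_i$ is at most that of $F_i+\Pi_i$, so
$$\mathbb E_xh_i^2\le1+\mathbb E_x(F_i+\Pi_i)^2\le1+2M^{20}\,\mathbb E_x(F_i+\Pi_i).$$
By independence,
$$\tilde{\mathbb E}_xH=\prod_i\mathbb E_xh_i^2\le\exp\big(2M^{20}(W^4+M)\big)\le\exp(W^7).$$
Markov's inequality gives $\tilde{\mathbb P}_x\big(H>e^{2W^7}\big)\le e^{-W^7}\le\varepsilon$.

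**Step 5: Every colour has many blockers.** Fix $x\in G$ and a colour $c$, and drop the arguments of $u$, $w$ and $\lambda$. Let
$$\bar b=\tilde{\mathbb E}_xb(Z,c)=\sum_i\mathbb E_x[h_iB_i^c].$$
We show that $\bar b\ge2u^\gamma$. Each of the following cases uses one of the three summands in (10).

- *$c$ is exceptional.* Then $\lambda<6w^\gamma\le w$, so $u=w$. The summand $\Pi_i$ gives $\bar b\ge2w^\gamma$.
- *$c$ is not exceptional and $\lambda\le W$.* Every pair with $B_i^c(x,y)=1$ is forced, so the summand $F_i$ gives $\bar b\ge\lambda/3$. If $u=w$, then $\lambda/3\ge2w^\gamma$ because $c$ is not exceptional. Otherwise $u=\lambda\ge s$, and $\lambda/3\ge2\lambda^\gamma$.
- *$\lambda>W$.* Then $u=\lambda$. By (R1), the summand $1$ gives $\bar b\ge\lambda/(3M)$. This is at least $2\lambda^\gamma$, since $\lambda^{3/4}\ge M^6\ge6M$.

Under $\tilde{\mathbb P}_x$, the count $b(Z,c)$ is a sum of independent indicators. By Lemma 13,
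$$\tilde{\mathbb P}_x\big(b(Z,c)<u^\gamma\big)\le e^{-u^\gamma/4}\le e^{-u^\delta/4}\le u^{-4}.$$
The last step holds because $u^\delta\ge\Gamma\ge(16/\delta)^2$, so that $4\ln u\le(4/\delta)u^{\delta/2}\le u^\delta/4$.

By (9) with both parameters equal to $2r$,
$$\sum_c\mu\big(u(\cdot,c)^{-4}\big)\le\sum_r3K(2r)^{1+\delta}r^{-4}\le16Ks^{-2}\le\varepsilon .$$
So the views $z$ with $b(z,c)<u(x,c)^\gamma$ for some $c$ have $\mu^+$-measure at most $\varepsilon$.

**Step 6: The new weighting.** Let $(\varphi',\psi')$ be the restriction of $(\varphi^+,\psi^+)$ to the views $z$ with
$$H(z)\le e^{2W^7}\qquad\text{and}\qquad b(z,c)\ge u(x,c)^\gamma\text{ for all }c.$$
By Steps 2, 4 and 5, its mass is at least $\mu(1)-4\varepsilon$. The required bound on $b$ holds because $w'\le u$.

For (R1), we have $\varphi'\le Me^{2W^7}\le M_{t+1}$. On pairs that survive the restriction, $\bar\psi_i\le\bar\varphi h_i$ and $h_i\ge1/3$ give
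$$\psi_i'(z,z')\le\varphi'(z)\,\frac{H(z')}{h_i(y,x)}\le3e^{2W^7}\varphi'(z)\le M_{t+1}\varphi'(z).$$

For (R2), note first that $s\le w'\le W\le M_{t+1}$. Fix $c$ and $r\ge s$, and let $S=\{x:\min\{W,u(x,c)\}\le r\}$. We claim that $(\bar\varphi,\bar\psi)$ is $3\kappa_tr^\delta$-dense on $S$.

- Suppose $r<W$. On $S$ we have $w(\cdot,c)\le r$ and $\lambda(\cdot,c)<W$. Every pair with both ends in $S$ is then forced, because one end blocks $c$ at the other. So $\psi$ was divided only by $3$ on these pairs, and the claim follows from (R2) for the old weighting.
- Suppose $r\ge W$. The old weighting is $\kappa_tM^\delta$-dense on all views, and $\psi$ was divided by at most $3M$. The claim follows from $3\kappa_tM^{1+\delta}\le3\kappa_tM^2=3\kappa_tW^\delta\le3\kappa_tr^\delta$.

By Lemma 9, the lift is $600J^2\kappa_tr^\delta$-dense on $\{z:x\in S\}=\{z:w'(z,c)\le r\}$. This constant equals $\kappa_{t+1}r^\delta$, and restriction preserves density. ∎

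### 6.3 Putting Everything Together: Proof of Theorem 3

Restrict the uniform $0$-weighting to the views with $\sigma(x,c)>N_0$ for all $c$, and give every colour rank $s$. This weighting is robust. By Lemma 10, its mass is at least $1-8CN_0^{-9}\ge1-\varepsilon$.

Given a robust $t$-weighting with $t<T$, apply Proposition 12. If $t+1<T$, restrict the result further to the views with
$$\sigma(z,c)\ge\min\{N_{t+1},b(z,c)\}\qquad\text{for all }c .$$
By Lemma 11 and (R1), this removes mass at most
$$M_{t+1}\cdot\frac{40JK}{N_{t+1}}\le\frac{40K^2}s\le\varepsilon .$$
Restriction preserves (R1) and (R2). Since $N_{t+1}\ge w'\ge1$, the restricted weighting also satisfies (R3), so it is robust.

After $T$ steps we have a $T$-weighting of mass at least $1-5T\varepsilon>1/2$. Its function $\varphi$ is at most $M_T$ and is supported on views in which every colour has a blocker under the rule (8). Let $Z$ now be the $T$-view of the root. By (7),
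$$\mathbb P\big(b(Z,c)\ge1\text{ for all }c\big)\ge\frac1{2M_T}\ge\frac1\tau .$$

On this event, either $A(Z)=\bot$, or there are $c$ and $i$ with $A(Z)=c$ and $B_i^c(X,Y_i)=1$. For fixed $c$ and $i$, the latter has probability
$$\mathbb E\big[a_i^c(X,Y_i)B_i^c(X,Y_i)\big]\le\mathbb E\sqrt{a_i^c(X,Y_i)\,a_i^c(Y_i,X)}\le\sqrt{\mathbb P\big(A(Z)=A(Z_i)=c\big)}\le\sqrt p .$$
Here we used (8), Jensen's inequality and (V3). Summing over $c$ and $i$ gives $1/\tau\le p_\bot+q\Delta\sqrt p$. ∎

## 7 Finite Trees (Proof of Theorem 1)

*Proof of Theorem 1.* We may assume that every vertex always outputs a colour in $[q]$, since replacing other outputs by $1$ does not lower the success probability. As $C\le\tau\le\Delta$, we have $q\Delta\tau\le\Delta^4$. So Theorem 3 gives $p\ge\Delta^{-8}$ for every rule that never outputs $\bot$.

**The tree.** Let $D=\Delta^{2T+14}$. Take $\lfloor n/D\rfloor$ copies of the ball of radius $T+2$ in the $\Delta$-regular tree. Each copy has at most $\Delta^{T+3}$ vertices. At all non-leaf vertices, use the edge numbers as ports. Join consecutive copies by edges between leaves, and attach the remaining vertices to a leaf as a path, using each leaf at most once. The result is an $n$-vertex tree of maximum degree $\Delta$.

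Reserve a separate block of $D$ identifiers for each copy. Independently for each copy, assign distinct identifiers from its block uniformly at random. Give the unused identifiers to the path.

**One copy.** Fix the shared random string and one copy. On the infinite tree, let a label consist of a uniform identifier from the block of this copy and a private random string. Define $A$ to be the output of the algorithm on $T$-views with distinct identifiers, and to be $1$ on all other views. Under $A$, the root has the same colour as a neighbour with probability at least $\Delta^{-8}$.

Two identifiers within distance $T+2$ of the root coincide with probability at most $\Delta^{2T+6}/(2D)=\Delta^{-8}/2$. Conditioned on no coincidence, these labels are distributed as in our copy, and $A$ agrees with the algorithm at the root and its neighbours. So the centre of the copy has the same colour as a neighbour with probability at least $\Delta^{-8}/2$.

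**All copies.** Given the shared string, these events are independent for different copies. The algorithm therefore succeeds with probability at most
$$\exp\Big(-\frac n{2D}\cdot\frac{\Delta^{-8}}2\Big)=\exp\Big(-\frac n{4\Delta^{2T+22}}\Big)\le e^{-\sqrt n/4}.$$
The last step uses $n\ge\Delta^{48T}\ge\Delta^{4T+44}$. Averaging over the shared string, some fixed assignment of identifiers satisfies the same bound. ∎

*Proof of Corollary 2.* Let $J=\log^*\Delta$, and let $T$ be the minimum in the statement. We may assume $T\ge1$. Since $T\le J$ and $CJ\ge2$,
$$(CJ)^{10^{4T}}\le\exp^{(2)}(11CJ)\le\exp^{(4)}(CJ).$$
Hence
$$\tau\le\exp^{(T+4+\log^*(CJ))}(1)\le\exp^{(J-1)}(1)<\Delta.$$
Also $n\ge\Delta^{48T}$. So Theorem 1 rules out algorithms with at most $T$ rounds. ∎

## 8 Matching Algorithms (Proof of Theorem 4)

*Proof of part 1.* For $1\le j\le T$, let $r_j=\ln^{(T-j+1)}n$ and $k_j=\lceil5r_j\rceil$. Then $r_1>1$, $r_{j+1}=e^{r_j}\ge2r_j$ and $r_T=\ln n$. Let $d_1=\Delta$, and let $d_j=\lceil6\Delta r_j^{-3}+5\ln n\rceil$ for $j\ge2$.

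In round $j$ of MCT, every uncoloured vertex makes $k_j$ independent uniform draws from a fresh palette of $2d_jk_j$ colours. No edge ever becomes monochromatic. The total number of colours is
$$\sum_j2d_jk_j=O(\Delta r_1+\ln^2n).$$

Suppose that before round $j$ every vertex has at most $d_j$ uncoloured neighbours. As in [BEPS16], reveal the draws in order of increasing identifier. Whether a vertex gets coloured is determined once its own draws are revealed. Its earlier neighbours cover at most half of the palette. So, conditioned on all earlier draws, it stays uncoloured with probability at most $2^{-k_j}\le e^{-3r_j}$.

For $j<T$, the number of uncoloured neighbours of any vertex after round $j$ is therefore stochastically dominated by $\operatorname{Bin}(\Delta,r_{j+1}^{-3})$. By Lemma 13, it exceeds $d_{j+1}$ with probability at most $n^{-3}$. In round $T$, each vertex stays uncoloured with probability at most $n^{-3}$. A union bound over vertices and rounds finishes the proof. ∎

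*Proof of part 2.* Following [BE10], in each round remove all vertices that have at most $\sqrt\Delta$ remaining neighbours. In a forest, at most a $2/\sqrt\Delta\le\Delta^{-1/4}$ fraction of the vertices survives such a round. So all vertices are removed after $O(\log_\Delta n)$ rounds.

Orient each edge towards the endpoint that was removed later, breaking ties by identifier. Every out-degree is at most $\sqrt\Delta$. Each vertex now draws $k=\lceil3\ln n\rceil$ colours from $[\Delta+1]$ and adopts one that no out-neighbour has drawn. Its out-neighbours cover at most $k\sqrt\Delta\le\Delta/2$ colours, so it fails with probability at most $2^{-k}\le n^{-2}$. ∎

*Proof of Corollary 5.* We use the following result of Halldórsson, Nolin and Tonoyan [HNT21]: graphs with $\Delta\ge\log^{2+\Omega(1)}n$ can be $(\Delta+1)$-coloured in $O(\log^*n)$ rounds w.h.p.

For $\Delta\ge\ln n$ we have $\log^*\Delta\ge\log^*n-1$, so Corollary 2 gives the lower bounds in parts 1 and 2. The upper bounds follow from [HNT21] and Theorem 4, where we take $T=\log^*n-1$ for $C\Delta$-colouring.

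For part 3, the condition $\tau\le\Delta$ is equivalent to
$$q\le\Delta\cdot\frac{(\ln^{(T)}\Delta)^{10^{-4T}}}{\log^*\Delta}.$$
Theorem 1 then gives the lower bound, and Theorem 4 gives the upper bound. ∎

## References

- [BBKO22] A. Balliu, S. Brandt, F. Kuhn, D. Olivetti. Distributed Δ-coloring plays hide-and-seek. STOC 2022.
- [BCDO26] A. Balliu, F. Casagrande, F. d'Amore, D. Olivetti. New hardness results for the LOCAL model via a simple self-reduction. PODC 2026.
- [BDO26] A. Balliu, F. d'Amore, D. Olivetti. Distributed lower bounds via automatic self-reduction. arXiv:2609.34753.
- [BE10] L. Barenboim, M. Elkin. Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition. Distributed Computing, 2010.
- [BEPS16] L. Barenboim, M. Elkin, S. Pettie, J. Schneider. The locality of distributed symmetry breaking. J. ACM, 2016.
- [BFH+16] S. Brandt, O. Fischer, J. Hirvonen, B. Keller, T. Lempiäinen, J. Rybicki, J. Suomela, J. Uitto. A lower bound for the distributed Lovász local lemma. STOC 2016.
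- [Bra19] S. Brandt. An automatic speedup theorem for distributed problems. PODC 2019.
- [CLP18] Y.-J. Chang, W. Li, S. Pettie. An optimal distributed (Δ+1)-coloring algorithm? STOC 2018.
- [FK26] M. Fuchs, F. Kuhn. Distributed (Δ+1)-coloring in O(√Δ + log* n) rounds. arXiv:2610.16575.
- [GG24] M. Ghaffari, C. Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. FOCS 2024.
- [HKMS16] D. Hefetz, F. Kuhn, Y. Maus, A. Steger. Polynomial lower bound for distributed graph coloring in a weak LOCAL model. DISC 2016.
- [HNT21] M. M. Halldórsson, A. Nolin, T. Tonoyan. Ultrafast distributed coloring of high degree graphs. arXiv:2105.04700.
- [KP11] K. Kothapalli, S. Pemmaraju. Distributed graph coloring in a few rounds. PODC 2011.
- [KS25] S. Khoury, A. Schild. Round elimination via self-reduction. FOCS 2025.
- [KS26] S. Khoury, A. Schild. No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model. arXiv:2610.18215.
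- [KW06] F. Kuhn, R. Wattenhofer. On the complexity of distributed graph coloring. PODC 2006.
- [Lin92] N. Linial. Locality in distributed graph algorithms. SIAM J. Comput., 1992.
- [LLP26] K. Lakis, J. Lengler, A. Pittet. Distributed colouring with 4/3 χ colours for hyperbolic random graphs. arXiv:2607.20360.
- [Mau21] Y. Maus. Distributed graph coloring made easy. SPAA 2021.
- [MR25] Y. Maus, J. Ruff. On distributed colouring of hyperbolic random graphs. arXiv:2505.19109.
- [MRSS26] Y. Maus, J. Ruff, S. Simons, G. Skretas. Distributed symmetry breaking on hyperbolic random graphs. arXiv:2607.09170.
- [MS65] T. S. Motzkin, E. G. Straus. Maxima for graphs and a new proof of a theorem of Turán. Canad. J. Math., 1965.
- [MU05] M. Mitzenmacher, E. Upfal. Probability and Computing. Cambridge University Press, 2005.
- [Nao91] M. Naor. A lower bound on probabilistic algorithms for distributive ring coloring. SIAM J. Discrete Math., 1991.
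- [RV17] M. Rahman, B. Virág. Local algorithms for independent sets are half-optimal. Ann. Probab., 2017.
- [SV93] M. Szegedy, S. Vishwanathan. Locality based graph coloring. STOC 1993.
- [SW10] J. Schneider, R. Wattenhofer. A new technique for distributed symmetry breaking. PODC 2010.

## A Concentration Bounds

**Lemma 13 (Chernoff bounds [MU05, Theorems 4.4 and 4.5]).** *Let $L$ be a sum of independent $\{0,1\}$-valued random variables, with $\mathbb EL=m$. Then $\mathbb P(L\le m/2)\le e^{-m/8}$, and $\mathbb P(L\ge r)\le2^{-r}$ for every $r\ge6m$.*
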